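\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\e{{\varepsilon}}
\def\p{\partial}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\diag{{\rm diag}}
\def\pf{\par\noindent{\bf Proof.} }
\def\qed{\hfill$\Box$\par\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]

\title{Necessity of the null and Agemi conditions and the exact lifespan
of small solutions to scalar nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lower bounds of the lifespan in the general theory of nonlinear wave equations
are known to be optimal because particular equations blow up.
We ask which equations attain them, and answer this for all scalar quasilinear
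equations whose nonlinear term depends only on derivatives of the unknown function.

In particular, let $F$ be any quadratic form violating the null condition.
For all nonzero data $f,g\in C_0^\infty(\R^3)$ and small $\e$, the solution of
$u_{tt}-\Delta u=F(Du)$ with data $(\e f,\e g)$ blows up, and $\e\log T(\e)$ converges
to the constant in the lower bound of John and H\"ormander.
The same holds in $\R^2$, with $\e^2\log T(\e)$, for every cubic form violating
Agemi's condition. Thus both conditions are necessary as well as sufficient
for global existence. If the second order terms violate the null condition,
the same conclusion holds with arbitrary semilinear terms.
No sign, symmetry or nondegeneracy is required of the data.
\end{abstract}

\section{Introduction}

The general theory of nonlinear wave equations deals with the problem
\begin{equation}\label{IVP}
\left\{
\begin{array}{l}
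u_{tt}-\Delta u=H(u,Du,D_xDu)\quad\mbox{in}\quad\R^n\times[0,\infty),\\
u(x,0)=\e f(x),\quad u_t(x,0)=\e g(x).
\end{array}\right.
\end{equation}
Here $D=(\p_0,\dots,\p_n)$, $\p_0=\p_t$, the functions $f,g$ are smooth and supported in
$\{|x|\le R\}$, $\e>0$ is small, and $H$ is smooth near the origin and vanishes there to
order $1+\alpha$. The theory bounds the lifespan $T(\e)$ from below in terms of $n$ and
$\alpha$; see Li and Chen \cite{LC92}. A bound is called optimal if some equation attains
its order for some data. In this sense the case $(n,\alpha)=(4,1)$ was settled by
Takamura and Wakasa \cite{TW11}, using $H=u^2$. The next question, which the same authors
discuss in \cite{TW14}, is to find the criterion on $H$ that separates global existence
from almost global existence.

We study this question for
\begin{equation}\label{H}
H=\sum_{i+j\ge1}G_{ij}(Du)\p_i\p_ju+F(Du),
\end{equation}
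where $G_{ij}=G_{ji}=O(|Du|^\alpha)$ and $F=O(|Du|^{1+\alpha})$.
For such $H$ and $n\ge2$, small solutions are global except in the three cases below.
The last row shows the slow time
\[
s_\e(t)=\e^\alpha\int_1^tr^{-m\alpha}dr,\qquad m=\frac{n-1}2.
\]
\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
$(n,\alpha)$ & $(2,1)$ & $(2,2)$ & $(3,1)$\\
\hline\hline
$T(\e)\ge$ & $c\e^{-2}$ & $\exp(c\e^{-2})$ & $\exp(c\e^{-1})$\\
\hline
$s_\e(t)$ & $2\e(\sqrt t-1)$ & $\e^2\log t$ & $\e\log t$\\
\hline
\end{tabular}
\end{center}
Throughout the paper $(n,\alpha)$ is one of these pairs.

Write $x=r\omega$ with $|\omega|=1$, and put $q=t-r$ and $\wh\omega=(1,-\omega)$.
Let $G^0_{ij}$ and $F^0$ be the Taylor parts of $G_{ij}$ and $F$ of degrees $\alpha$ and
$1+\alpha$, and set
\[
a(\omega)=-\frac12\sum G^0_{ij}(\wh\omega)\wh\omega_i\wh\omega_j,
\qquad b(\omega)=\frac12F^0(\wh\omega).
\]
The structural condition to be examined is
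\begin{equation}\label{null}
a\equiv0\quad\mbox{and}\quad
\left\{\begin{array}{ll}
b\equiv0&\mbox{if}\ \alpha=1,\\
b\le0&\mbox{if}\ \alpha=2.
\end{array}\right.
\end{equation}
For $\alpha=1$ this is the null condition. Christodoulou \cite{C86} and Klainerman
\cite{K86} proved that for $n=3$ it gives global solutions, with $|Du|+|D^2u|=O(\e)$.
For $\alpha=2$ it is Agemi's condition. When $H=F(Du)$ is a cubic form, Hoshiga \cite{Ho08}
and Kubo \cite{Ku07} proved that it gives global solutions for small $\e$.
It is suggested in \cite{TW14} that it might also be necessary.

Let $u^0$ be the free solution with data $(f,g)$, and let
\[
W_0(q,\omega)=\lim_{r\to\infty}r^m\,u^0_t(r\omega,r+q).
\]
Near the light cone one expects $Du\approx\e r^{-m}W(s_\e(r),q,\omega)\,\wh\omega$, where
$W$ solves H\"ormander's asymptotic equation
\begin{equation}\label{AE}
W_s+aW^\alpha W_q=bW^{1+\alpha},\qquad W|_{s=0}=W_0.
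\end{equation}
Its blow-up time $\tau_*$ is given by
\begin{equation}\label{tau}
\frac1{\tau_*}=\sup_{q,\omega}\zeta(q,\omega),\qquad
\zeta=\alpha bW_0^\alpha-a\,\p_q(W_0^\alpha).
\end{equation}
The lower bound $\liminf_{\e\to0}s_\e(T(\e))\ge\tau_*$ goes back to John \cite{J87},
H\"ormander \cite{H87,H97} and Godin \cite{G93}.

Upper bounds have come from two sources. The first is positivity. It applies to special
terms such as $u_t^2$ in John \cite{J81} and $u_t^3$ in Godin \cite{G93}, but not to an
indefinite term such as $u_{x_1}u_{x_2}$. Katayama and Kubo \cite{KK13} point out that
the bound $\limsup\e\log T(\e)\le\tau_*$ is not known in general for semilinear equations.
The second source is the theory of shock formation, for $a\not\equiv0$.
Alinhac \cite{A99,A01} proved blow-up at the time given by $\tau_*$ when $\zeta$ has a
unique nondegenerate maximum. In three dimensions, Christodoulou \cite{C07} and Speck
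\cite{S16} described shock formation in detail without this restriction.
Recently Klainerman, Wang, Yang and Yu \cite{KWYY26} obtained shock formation at the
predicted time for irrotational Euler flows with arbitrary small compactly supported data.
These works concern equations in which semilinear terms are absent or have a null
structure; see the survey \cite{HKSW16}.

Our theorem covers every $H$ of the form (\ref{H}) and all data.
For $0<\eta\le\infty$, let $T_\eta(\e)$ be the supremum of those $T$ for which (\ref{IVP})
has a $C^\infty$ solution on $\R^n\times[0,T)$ with $|Du|+|D^2u|<\eta$ at every point.
Thus $T(\e)=T_\infty(\e)$.

\begin{thm}\label{thm:main}
Let $H$ be of the form {\rm(\ref{H})}. Assume that {\rm(\ref{null})} fails and that
$(f,g)\not\equiv(0,0)$. Then $0<\tau_*<\infty$, and the following statements hold.

{\rm(i)} If $a\not\equiv0$, or if $H=F(Du)$ is a homogeneous polynomial of degree
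$1+\alpha$, then $T(\e)<\infty$ for small $\e$, and
\[
\lim_{\e\to0}s_\e(T(\e))=\tau_*.
\]

{\rm(ii)} In every case there is $\eta_0=\eta_0(H,f,g)>0$ such that
\[
\lim_{\e\to0}s_\e(T_\eta(\e))=\tau_*\quad\mbox{for}\ 0<\eta\le\eta_0.
\]
\end{thm}

Together with the existence theorems quoted above, this gives the criteria.

\begin{cor}\label{cor:main}
Fix any $(f,g)\not\equiv(0,0)$.

{\rm(i)} Let $n=3$ and let $H=F(Du)$ be a quadratic form. Then $T(\e)=\infty$ for all small
$\e$ if and only if $F$ is a constant multiple of $u_t^2-|\nabla u|^2$.

{\rm(ii)} Let $n=2$ and let $H=F(Du)$ be a cubic form. Then $T(\e)=\infty$ for all small
$\e$ if and only if Agemi's condition holds.

{\rm(iii)} Let $(n,\alpha)=(3,1)$ and let $H$ be any function of the form {\rm(\ref{H})}.
There are global solutions with $\sup(|Du|+|D^2u|)\to0$ as $\e\to0$ if and only if the null
condition holds.
\end{cor}

\begin{rem}
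For $F=0$, Theorem \ref{thm:main} overlaps with the works on shocks cited above, which also
describe the singularity. Our proof does not describe it.
The bound $\eta$ in {\rm(ii)} cannot be removed in general; see Remark \ref{rem:last}.
We do not treat nonlinear terms containing $u$ itself, and hence not the case $(4,1)$.
For such terms the null condition is not necessary, by Lindblad \cite{L08}.
\end{rem}

The difficulty is that the approximation by (\ref{AE}) loses derivatives and deteriorates
near the singularity. We do not follow the first singularity of $W$, which may be very
degenerate. By Sard's theorem there is a slightly later singular point which is not
influenced by the earlier ones, and near which (\ref{AE}) looks like an ordinary
differential equation. In Section 2 we show that such a singularity persists under
symmetric hyperbolic perturbations. The proof repeats a single estimate, made away from the
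singularity, on smaller and smaller scales. Section 3 shows that the solution follows $W$
up to the chosen point, and Section 4 combines the two facts.

The iteration of a rescaling is borrowed from the renormalization method of Bricmont,
Kupiainen and Lin \cite{BKL94}. The removal of unstable modes by changes of coordinates, and
the damping of high derivatives by rescaling, are used for shocks by Buckmaster, Shkoller
and Vicol \cite{BSV23}. Our two models correspond to the geometric and the ODE mechanisms of
blow-up in Alinhac \cite{A95}. Stability of ODE blow-up for certain other wave equations
with derivative nonlinearities is proved by Speck \cite{S20}.

\section{Blow-up for hyperbolic systems close to an ODE}

In this section $X=(t,x)\in\R\times\R^n$ are auxiliary variables, and the unknown is
$v=(w,z)\in\R\times\R^n$. A {\it system} $S$ is an equation
\begin{equation}\label{S}
\sum_{j=0}^nA^j(X,v)\p_jv=B(X,v)
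\end{equation}
with smooth coefficients and symmetric matrices $A^j$. No sign is imposed on $A^0$.
By $\|S-\bar S\|_{C^k}$ we mean the $C^k$ distance between the coefficients of two systems.
Whenever we substitute $v=M\wt v+v_0(X)$, we multiply the system by $M^T$, so that it
remains symmetric.

We start with the usual continuous dependence theorem, in local form;
compare Majda \cite[Chapter 2]{M84}.

\begin{lem}\label{lem:stab}
Let $k\ge12$ and ${\cal C}=\{t_1\le t\le t_2,\ |x|\le c_1-c_2t\}$, where $c_2>0$ and
$c_1>c_2t_2$. Let $\bar v$ be a smooth solution of $\bar S$ on ${\cal C}$, and assume that
$c_2\bar A^0+\sum_{j\ge1}\theta_j\bar A^j$ is positive definite on its graph for
$|\theta|\le1$. Let ${\cal N}$ be a neighbourhood of this graph.
Then there is a constant $C$ with the following property.
Suppose that $v\in C^\infty({\cal C})$ solves $S$ wherever $(X,v(X))\in{\cal N}$, and that
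\[
\sigma=\|S-\bar S\|_{C^k({\cal N})}+\|(v-\bar v)(t_0)\|_{H^k}\le1/C
\]
for some $t_0\in[t_1,t_2)$. Then, on each time slice of ${\cal C}$ with $t\ge t_0$, all
space-time derivatives of $v-\bar v$ of order at most $k$ have $L^2$ norm at most $C\sigma$.
\end{lem}

\pf
The difference $U=v-\bar v$ satisfies
$\sum A^j(X,v)\p_jU=B(X,v)-\sum A^j(X,v)\p_j\bar v$.
As long as $\|U(t)\|_{H^k}$ is small, the right hand side is $O(\sigma+\|U(t)\|_{H^k})$ in
$H^k$, the matrix $A^0$ is positive, and the energy flux through the lateral boundary has
the good sign. Differentiate up to $k$ times in $x$. The energy identity, the commutator
estimate and Gronwall's inequality give $\|U(t)\|_{H^k}\le C\sigma$, which closes the
continuity argument. Time derivatives are obtained from the equation.
\qed

From now on in this section, $k=12$ and $\bar S$ is one of the following two models,
with the solution $\bar v=(\bar w(t),0)$ for $t<0$:
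\[
\begin{array}{llll}
{\rm(M1)}& ww_t=-1,\ z_t=0,& \bar w=(-2t)^{1/2},& d=(12,5,6,9),\\
{\rm(M2)}& w_t=w^{1+\alpha},\ z_t=0,& \bar w=(-\alpha t)^{-1/\alpha},&
d=(3,2,-3/\alpha,-3/\alpha).
\end{array}
\]
The exponents $d=(d_0,d_1,d_2,d_3)$ define a dilation
\[
(Z_\lambda v)(t,x)=(\lambda^{-d_2}w,\lambda^{-d_3}z)(\lambda^{d_0}t,\lambda^{d_1}x),
\]
which leaves $\bar v$ fixed. Set
\[
\Omega=\{|t|\le5,\ |x|\le5\},\qquad
\Sigma_i=\{-i-1<t<-1/i,\ |x|<i+1\}\quad(i=1,2,3).
\]
Given $\lambda\in(0,1/2)$, put $K=\Omega\times\{|v|\le\Lambda\}$, where $\Lambda=5$ for (M1)
and $\Lambda=5\lambda^{-3}$ for (M2). We call a pair $(S,v)$ {\it $\delta$-admissible} if
$v\in C^\infty(\Omega)$, $v$ solves $S$ wherever $|v|<\Lambda$, and
\begin{equation}\label{adm}
\|S-\bar S\|_{C^k(K)}\le\delta^2,\qquad\|v-\bar v\|_{H^k(\Sigma_1)}\le\delta.
\end{equation}
Note that $v$ is required to be smooth across $t=0$, where $\bar v$ is singular.
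The next lemma is one step of the iteration.

\begin{lem}\label{lem:step}
There is a constant $C_0$, independent of $\lambda$, such that the following holds when
$\delta$ is small enough in terms of $\lambda$. If $(S,v)$ is $\delta$-admissible, there are
polynomials $\psi(x)\in\R$ and $\ell(x)\in\R^n$, with coefficients bounded by $C_0\delta$,
such that $v^\sharp(t,x)=v(t+\psi(x),x)-(0,\ell(x))$ satisfies
\[
\|Z_\lambda v^\sharp-\bar v\|_{H^k(\Sigma_2)}\le C_0\lambda\delta.
\]
For {\rm(M1)} we have $\deg\psi\le2$ and $\deg\ell\le1$.
For {\rm(M2)} we have $\deg\psi\le1$ and $\ell=0$.
\end{lem}

\pf
Constants depending on $\lambda$ carry a subscript. Put $U=v-\bar v=(U_1,z)$.
By (\ref{adm}) there is $t_0\in(-2,-1)$ with $\|U(t_0)\|_{H^k(|x|<2)}\le\delta$.
Lemma \ref{lem:stab} shows that the derivatives of $U$ up to order $k$ are
$O_\lambda(\delta)$ in $L^2$ on every slice of
\[
{\cal C}=\{t_0\le t\le-\lambda^{d_0}/3,\ |x|\le1-t/2\}.
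\]
Solve $S$ for $v_t$, and expand the right hand side of the model about $\bar v$. This gives
\begin{equation}\label{lin}
U_t+\sum_{j\ge1}(A^0)^{-1}A^j\p_jU=\frac{\bar w''}{\bar w'}(U_1,0)+O_\lambda(\delta^2),
\end{equation}
where the error is estimated on each slice together with its derivatives up to order $k$.
Since $A^j=O(\delta^2)$ for $j\ge1$, the function $Y=(U_1/\bar w',z)$ satisfies
\begin{equation}\label{Yt}
\|\p_tY\|_{H^{k-1}({\cal C})}\le C_\lambda\delta^2.
\end{equation}

This loses one derivative, so we treat $V=\p_x^IU$ with $|I|=k$ separately.
Apply $\p_x^I$ to (\ref{lin}), multiply by $A^0$, and let ${\cal E}(t)=\int V\cdot A^0V\,dx$.
The commutators are $O_\lambda(\delta^2)$ in $L^2$. Moreover,
$A^0(X,v)=\bar A^0(\bar v)+O_\lambda(\delta)$ in $C^1$, the diagonal matrix
$\bar A^0(\bar v)$ is nonincreasing in $t$, and $0<\bar w''/\bar w'\le2/|t|$. Hence
\[
{\cal E}'\le\left(\frac4{|t|}+C_\lambda\delta\right){\cal E}
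+C_\lambda\delta^2{\cal E}^{1/2}.
\]
For small $\delta$ it follows that ${\cal E}^{1/2}\le C\delta t^{-2}$.
As $A^0\ge c|t|^{1/2}$, we obtain
\begin{equation}\label{top}
\|\p_x^IU(t)\|_{L^2}\le C\delta|t|^{-3}\qquad(|I|=k),
\end{equation}
with $C$ independent of $\lambda$.

Let $-\psi$ and $\ell$ be the Taylor polynomials of $Y_1(t_0,\cdot)$ and $z(t_0,\cdot)$ at
$x=0$ of the stated degrees, with $\ell=0$ for (M2). By Sobolev's inequality their
coefficients are $O(\delta)$. Put $\wt U=U-(-\psi\bar w',\ell)$. Then
\[
Z_\lambda\wt U=\left(\lambda^{-d_0}\bar w'(t)(Y_1+\psi),\ \lambda^{-d_3}(z-\ell)\right),
\]
where $Y_1,\psi,z,\ell$ are evaluated at $(\lambda^{d_0}t,\lambda^{d_1}x)$. We claim that
\begin{equation}\label{gain}
\|Z_\lambda\wt U\|_{H^k(\Sigma_3)}\le C\lambda\delta+C_\lambda\delta^2.
\end{equation}
By (\ref{top}), the pure $x$-derivatives of order $k$ are bounded by
$C\delta\lambda^{d_1(k-n/2)-3d_0-d_3}$. This exponent exceeds 1 for both models.
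In all other derivatives, (\ref{Yt}) allows us to replace $Y$ by $Y(t_0,\cdot)$ at the cost of
$C_\lambda\delta^2$. If $\varphi\in H^k(|x|<2)$ vanishes to order $l\le3$ at the origin, then
\[
\|\varphi(\mu\,\cdot)\|_{H^k(|x|<4)}\le C\mu^l\|\varphi\|_{H^k}\qquad(0<\mu\le1/4).
\]
Indeed, one uses $H^k\subset C^{k-2}$ for derivatives of order at most $k-2$, and scaling of
the $L^2$ norm for the others. For the two components this produces the factors
$\lambda^{15-12}$ and $\lambda^{10-9}$ in (M1), and $\lambda^{4-3}$ and $\lambda^{3/\alpha}$
in (M2). Thus (\ref{gain}) holds.

Finally, $v=(\bar w(t-\psi),\ell)+\wt U+O_\lambda(\delta^2)$, with the error in
$C^k({\cal C})$. In the dilated variables the map $(t,x)\mapsto(t+\psi(x),x)$ differs from
the identity by $O_\lambda(\delta)$ in $C^k$, and sends $\Sigma_2$ into $\Sigma_3$.
The lemma therefore follows from (\ref{gain}).
\qed

For (M1) we also have to keep the system close to the model.
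We call $S$ {\it normalized} if, at $(X,v)=(0,0)$,
\begin{equation}\label{norm}
A^0=\diag(0,I),\quad\p_wA^0_{11}=1,\quad\nabla_xA^0_{11}=0,\quad B_1=-1.
\end{equation}
With $M=\diag(\lambda^6,\lambda^9I)$, the function $Z_\lambda v$ solves the system
$Z_\lambda S$ whose coefficients are
\[
\lambda^{-18}MA^0M,\qquad\lambda^{-11}MA^jM\quad(j\ge1),\qquad\lambda^{-6}MB,
\]
evaluated at $(\lambda^{12}t,\lambda^5x,Mv)$. Let $S$ be normalized. At these arguments,
$A^0_{11}-w$ is of order $\lambda^9$, while the other entries of $A^0-\bar A^0$, and $B_1+1$,
are of order $\lambda^5$. The same orders hold for derivatives in the dilated variables.
Hence, for any ball ${\cal N}$ about the origin and small $\lambda$,
\begin{equation}\label{contract}
\|Z_\lambda S-\bar S\|_{C^k(K)}\le C\lambda\|S-\bar S\|_{C^k({\cal N})}.
\end{equation}

\begin{prop}\label{prop:M1}
For {\rm(M1)} there is $\delta>0$ such that no pair is $\delta$-admissible.
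\end{prop}

\pf
Let $(S,v)$ be $\delta$-admissible, and take $v^\sharp$ from Lemma \ref{lem:step}.
The substitution $v\mapsto v^\sharp$ leaves (M1) unchanged. So $v^\sharp$ solves a system
within $C\delta^2$ of $\bar S$ on a fixed ball about the origin.

We normalize this system in four steps.
First, $\det A^0(0,(w,0))=w+O(\delta^2)$, so a translation of $w$ by $O(\delta^2)$ makes
$A^0(0,0)$ singular.
Second, a linear substitution with matrix $I+O(\delta^2)$ turns $A^0(0,0)$ into $\diag(0,I)$.
Third, the part of $A^0_{11}$ linear in $(w,x)$ is now $cw+c'\cdot x$, with
$c=1+O(\delta^2)$ and $c'=O(\delta^2)$, and we take $w+c'\cdot x/c$ as the new $w$.
Fourth, we multiply $w$, $z$ and the whole system by three constants $1+O(\delta^2)$ to
obtain all of (\ref{norm}).
These steps change the system by $O(\delta^2)$, and they change $Z_\lambda v^\sharp$ by
$O_\lambda(\delta^2)$ in $H^k(\Sigma_2)$.

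Apply $Z_\lambda$ to the normalized pair, and call the result $(S',v')$. Then $v'$ is smooth
on $\Omega$. It solves $S'$ wherever $|v'|<5$, since $|v|<5$ at the corresponding point.
By (\ref{contract}) and Lemma \ref{lem:step},
\[
\|S'-\bar S\|_{C^k(K)}\le C\lambda\delta^2,\qquad
\|v'-\bar v\|_{H^k(\Sigma_1)}\le C_0\lambda\delta+C_\lambda\delta^2.
\]
Fix first $\lambda$ and then $\delta$ small, independently of the pair.
Then $(S',v')$ is again $\delta$-admissible.
All shifts used above are independent of $t$, so that
\[
\max_\Omega|\p_tv'|\le2\lambda^3\max_\Omega|\p_tv|\le\frac12\max_\Omega|\p_tv|.
\]
Repeating the construction gives admissible pairs with arbitrarily small
$\max_\Omega|\p_tv|$. This contradicts (\ref{adm}), because $|\bar w'|\ge1/2$ on $\Sigma_1$.
\qed

For (M2), fix $\lambda$ with $C_0\lambda\le1$. Then fix $\delta$ so small that Lemma
\ref{lem:step} applies, that $4C_0\delta\le1$, and that the second inequality of (\ref{adm})
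implies $\|v-\bar v\|_{C^1(\Sigma_1)}\le1/100$.
For an integer $j\ge0$ and an affine function $\psi$, set
\begin{equation}\label{zoom}
v_{j,\psi}(t,x)=\lambda^{3j/\alpha}v\left(\lambda^{3j}t+\psi(\lambda^{2j}x),\lambda^{2j}x\right).
\end{equation}
If $v$ solves $S$, then $v_{j,\psi}$ solves the system $S_{j,\psi}$ with coefficients
\begin{equation}\label{zoomS}
A^0-\sum_{i\ge1}(\p_i\psi)A^i,\qquad\lambda^jA^i\quad(i\ge1),\qquad
\lambda^{3j(1+\alpha)/\alpha}B,
\end{equation}
evaluated at the original values of $X$ and $v$.

\begin{prop}\label{prop:M2}
Let $v$ be a smooth solution of $S$ on $\{|t|\le11\lambda^{3j_0},\ |x|\le5\lambda^{2j_0}\}$
with $\|v_{j_0,0}-\bar v\|_{H^k(\Sigma_1)}\le\delta$.
Then there are $J\ge j_0$ and an affine function $\psi$ with
\begin{equation}\label{psi}
|\psi(0)|\le\lambda^{3j_0},\qquad|\nabla\psi|\le\lambda^{j_0},
\end{equation}
such that $\|v_{J,\psi}-\bar v\|_{H^k(\Sigma_1)}\le\delta$, but $S_{J,\psi}$ is not a system
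on $K$ within distance $\delta^2$ of {\rm(M2)} in $C^k$.
\end{prop}

\pf
Start with $\psi_{j_0}=0$. If $(S_{j,\psi_j},v_{j,\psi_j})$ is $\delta$-admissible, let
$\psi^{(j)}$ be the affine function given by Lemma \ref{lem:step}, and put
\[
\psi_{j+1}(x)=\psi_j(x)+\lambda^{3j}\psi^{(j)}(\lambda^{-2j}x).
\]
Then $v_{j+1,\psi_{j+1}}=Z_\lambda(v_{j,\psi_j})^\sharp$ is within $\delta$ of $\bar v$ in
$H^k(\Sigma_1)$. Summing geometric series shows that every $\psi_j$ satisfies (\ref{psi}).
In particular, (\ref{zoom}) is defined on all of $\Omega$.
If the process never stopped, we would have $\max|v|\ge c\lambda^{-3j/\alpha}$ for every $j$,
although $v$ is bounded.
\qed

\section{Profile of the solution near the light cone}

The assumptions of Theorem \ref{thm:main} are in force from now on.
Every smooth solution of (\ref{IVP}) vanishes for $q\le-R$; see the appendix of
John \cite{J90}.

Let $\Gamma$ denote Klainerman's vector fields, that is, the translations, rotations,
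Lorentz boosts and $t\p_t+r\p_r$. We use the following facts on Friedlander's radiation
field, from H\"ormander \cite[Section 6.2]{H97}. The function $W_0$ is smooth, vanishes for
$q\le-R$, and satisfies
\begin{equation}\label{W0}
|\p_q^l\p_\omega^IW_0|\le C_{l,I}(1+|q|)^{-m-1-l},\qquad\int_{\R}W_0(q,\omega)\,dq=0.
\end{equation}
The free solution satisfies
\begin{equation}\label{free}
\begin{array}{l}
Du^0=O\left((1+t)^{-m}(1+|q|)^{-m-1}\right),\\
Du^0=r^{-m}W_0\,\wh\omega+O(r^{-m-1})\quad\mbox{for}\ r\ge(t+4)/4,
\end{array}
\end{equation}
and these bounds persist under any $\Gamma^I$. Finally, $W_0$ is, up to reflection and a
constant factor, a fractional derivative of ${\cal R}g-({\cal R}f)'$, where ${\cal R}$ is the
Radon transform. Hence $W_0(\cdot,\omega)\equiv0$ if and only if
$\wh g(\rho\omega)=i\rho\wh f(\rho\omega)$ for all $\rho\in\R$.

We first choose the singular point. Put $\xi=\alpha bW_0^\alpha$.

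\begin{lem}\label{lem:point}
We have $0<\tau_*<\infty$ and $\xi\le1/\tau_*$.
For every $\tau>\tau_*$ there is a point $(p_1,\omega_1)$ such that
$\zeta_1=\zeta(p_1,\omega_1)$ satisfies
\begin{equation}\label{point}
\zeta_1>1/\tau,\qquad\p_q\zeta(p_1,\omega_1)>0,\qquad
\zeta(p,\omega_1)<\zeta_1\quad\mbox{for}\ p<p_1.
\end{equation}
If $a\not\equiv0$, we can also arrange that $\sup_p\xi(p,\omega_1)<\zeta_1$.
\end{lem}

\pf
If $W_0(\cdot,\omega)\equiv0$ on an open set of $\omega$, then
$\wh g(\rho\omega)=i\rho\wh f(\rho\omega)$ for all $(\rho,\omega)$ by analyticity.
Replacing $(\rho,\omega)$ by $(-\rho,-\omega)$ gives $f=g=0$.
So $W_0(\cdot,\omega)\not\equiv0$ for a dense set of $\omega$.
For these $\omega$, it takes both signs by (\ref{W0}).

If $a\equiv0$, then $\zeta=\xi$, which is positive somewhere because (\ref{null}) fails.
Otherwise take such an $\omega$ with $a(\omega)\ne0$, and a zero $q_0$ of $W_0(\cdot,\omega)$
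such that $W_0\not\equiv0$ on $[-R,q_0]$. The function
\[
\zeta e^{-\alpha bq/a}=-a\,\p_q\left(W_0^\alpha e^{-\alpha bq/a}\right)
\]
has integral zero on this interval and does not vanish identically there.
Again $\zeta$ is positive somewhere. Since $\zeta$ is bounded, $0<\tau_*<\infty$.

If $a(\omega)b(\omega)=0$, then $\xi$ equals $\zeta$ or $0$ in the direction $\omega$.
Otherwise $\zeta=\xi-l\p_q\xi$ with $l=a/(\alpha b)$, and therefore
\[
\xi(q,\omega)=\int_0^\infty e^{-\rho}\zeta(q+l\rho,\omega)\,d\rho.
\]
This proves $\xi\le1/\tau_*$. Since $\xi$ and $\zeta$ tend to zero as $|q|\to\infty$, we also
see that $\sup_q\xi<\sup_q\zeta$ whenever $a(\omega)\ne0$ and $\sup_q\zeta>0$.

Choose $\omega_1$ with $\sup_q\zeta(q,\omega_1)>1/\tau$. If $a\not\equiv0$, we may take
$a(\omega_1)\ne0$, because $a$ is a polynomial. By Sard's theorem, $\zeta(\cdot,\omega_1)$ has
regular values $\zeta_1$ below and arbitrarily close to its maximum.
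Take one sufficiently close, and let $p_1$ be the smallest point where it is attained.
\qed

Along the characteristic starting from $q=p$, the solution of (\ref{AE}) is
\begin{equation}\label{char}
W=\frac{W_0(p,\omega)}{(1-s\xi(p,\omega))^{1/\alpha}},\qquad
q=Q(s,p,\omega)=p+a\int_0^s\frac{W_0(p,\omega)^\alpha}{1-s'\xi(p,\omega)}\,ds',
\end{equation}
and we have
\begin{equation}\label{Qp}
Q_s=aW^\alpha,\qquad Q_p=\frac{1-s\zeta}{1-s\xi}.
\end{equation}
Consider the open set
\[
{\cal G}=\{(s,p,\omega):\ s>0,\ s\zeta(p',\omega)<1\ \mbox{and}\ s\xi(p',\omega)<1\
\mbox{for all}\ p'\le p\}.
\]
The map $(s,p,\omega)\mapsto(s,Q,\omega)$ is a diffeomorphism of ${\cal G}$ onto its image,
with which we identify it. The set ${\cal G}$ contains $\{0<s<\tau_*\}$.
On compact subintervals of $0\le s<\tau_*$, the function $W$ and its $s$-derivatives obey
the bounds in (\ref{W0}).

The next proposition is the lower bound of \cite{J87,H87,H97,G93}.
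We recall its proof, in order to have all three cases in the form that we need.

\begin{prop}\label{prop:lower}
Let $\tau<\tau_*$ and $l\ge8$. For small $\e$ there is a smooth solution of
{\rm(\ref{IVP})} up to the time when $s_\e(t)=\tau$, and $|Du|+|D^2u|\le C\e$.
For $r\ge(t+4)/2$ and $|I|\le l-2$, it satisfies
\begin{equation}\label{approx}
\left|\Gamma^I\left(Du-\e r^{-m}W(s_\e(r),q,\omega)\wh\omega\right)\right|
\le C\e r^{-m}(\e^{1/2}+r^{-1}).
\end{equation}
\end{prop}

\pf
Set
\begin{equation}\label{h}
h=s_\e'(r)=(\e r^{-m})^\alpha.
\end{equation}
Let $\chi$ be a smooth function of $r/(t+4)$, equal to 0 below $1/4$ and to 1 above $1/2$.
Define
\[
u^1=\e u^0+\e\chi r^{-m}V(s_\e(r),q,\omega),\qquad V=\int_{-R}^q(W-W_0)\,dq'.
\]
All bounds below persist under $\Gamma^I$. On the support of $\chi V$, use the coordinates
$(q,r,\omega)$. Each $\Gamma$ is a combination of $(1+q^2)^{1/2}\p_q$, $r\p_r$ and angular
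derivatives with coefficients $O(1)$. Also $r\p_r$ acts on $V$ as $rh\p_s$, and $rh=O(1)$.
Hence $V$ is both $O(1)$ and $O(rh\log(2+t))$, and
\[
Du^1=O\left(\e(1+t)^{-m}(1+|q|)^{-1}\right).
\]

Where $\chi=1$, (\ref{free}) gives
\[
Du^1=\e r^{-m}\left(W\wh\omega+O(r^{-1})\right),\qquad
D^2u^1=\e r^{-m}\left(W_q\,\wh\omega\otimes\wh\omega+O(r^{-1})\right).
\]
In the same coordinates, $\Box=\p_t^2-\Delta$ satisfies
\[
r^m\Box r^{-m}=2\p_q\p_r-\p_r^2-r^{-2}(\Delta_\omega-m(m-1)).
\]
Using (\ref{AE}), we find that
\[
\begin{array}{l}
\Box u^1=\e r^{-m}h\left\{2W_s+O(r^{-1}\log(2+t))\right\},\\
H[u^1]=\e r^{-m}h\left\{2W_s+O(r^{-1})+O(r^{-m}(1+|q|)^{-1})\right\}.
\end{array}
\]
Where $\chi\ne1$, the quantities $1+|q|$ and $1+t$ are comparable. There both $\Box u^1$ and
$H[u^1]$ are $O(\e^{1+\alpha}(1+t)^{-m-m\alpha-1}\log(2+t))$. Consequently,
\[
\|\Gamma^I(\Box u^1-H[u^1])(t)\|_{L^2}\le C\e^{1+\alpha}(1+t)^{-m\alpha-1/2}\log(2+t).
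\]
The integral of this over our time interval is $O(\e^{3/2})$ in all three cases.

Let ${\cal E}=\sum_{|I|\le l}\|D\Gamma^I(u-u^1)\|_{L^2}$, so that ${\cal E}(0)=O(\e^2)$.
The Klainerman--Sobolev inequality bounds $|\Gamma^ID(u-u^1)|$ by $C(1+t)^{-m}{\cal E}$ for
$|I|\le l-2$. As long as ${\cal E}\le\e$, the energy inequality for
$\Box-\sum G_{ij}(Du)\p_i\p_j$ therefore yields
\[
{\cal E}(t)\le C\e^{3/2}+C\e^\alpha\int_0^t(1+t')^{-m\alpha}{\cal E}(t')\,dt'.
\]
Gronwall's inequality gives ${\cal E}\le C\e^{3/2}$.
The proposition follows by the continuity argument and the local existence theorem.
\qed

To go beyond $\tau_*$, we write (\ref{IVP}) as a symmetric system
$\sum A^j({\bf u})\p_j{\bf u}=B({\bf u})$ for ${\bf u}=(u_0,\dots,u_n)=Du$.
With $\wt G_{ij}=\delta_{ij}+G_{ij}$ for $i,j\ge1$, it is
\[
\begin{array}{l}
\frac12\left(\p_tu_0-2\sum_jG_{0j}\p_ju_0-\sum_{i,j}\wt G_{ij}\p_ju_i\right)=\frac12F,\\[4pt]
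\frac12\sum_j\wt G_{ij}(\p_tu_j-\p_ju_0)=0\qquad(i=1,\dots,n).
\end{array}
\]
Put $L(\omega,{\bf u})=A^0-\sum\omega_jA^j$. The matrix $L(\omega,0)$ is nonnegative, and its
kernel is spanned by $\wh\omega$. Direct computation gives
\begin{equation}\label{ident}
\wh\omega\cdot A^j(0)\wh\omega=\omega_j\quad(j\ge1),\qquad
\wh\omega\cdot L\wh\omega=-\frac12\sum G_{ij}\wh\omega_i\wh\omega_j,\qquad
\wh\omega\cdot B=\frac F2.
\end{equation}
The first identity implies that
\begin{equation}\label{div}
r^{-m}\wh\omega\cdot\sum_{j\ge1}A^j(0)\p_j(r^{-m}\wh\omega)
=\frac12{\rm div}\,(r^{1-n}\omega)=0.
\end{equation}

Let $y$ be local coordinates on the sphere, centred at a given direction.
Choose a smooth $(n+1)\times n$ matrix $E(y)$ whose columns are orthogonal to $\wh\omega$
and which satisfies $E^TL(\omega,0)E=I$. Define $v=(w,z)$ by
\begin{equation}\label{v}
Du=h^{1/\alpha}Pv,\qquad P=(\wh\omega,\ h^{1/2}E).
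\end{equation}
In the variables $(s,q,y)$, where $s=s_\e(r)$, it solves a symmetric system $S_\e$ with
coefficients
\begin{equation}\label{Se}
\begin{array}{c}
A^s=P^T\sum\omega_jA^jP,\quad A^q=h^{-1}P^TLP,\quad
A^{y_i}=h^{-1}P^T\sum(\p_jy_i)A^jP,\\[4pt]
B^\flat=h^{-1-1/\alpha}P^T\left\{B-\sum A^j\p_j(h^{1/\alpha}P)\,v\right\}.
\end{array}
\end{equation}
The sums are over $j\ge1$, and $A^j,L,B$ are evaluated at ${\bf u}=h^{1/\alpha}Pv$.

Let $s$ range over a compact subset of $(0,\infty)$. If $m\alpha=1$, then $rh=\e^\alpha$ and
$h=\e^\alpha\exp(-s\e^{-\alpha})$, and we put $\kappa=\e^{-\alpha}$.
If $(n,\alpha)=(2,1)$, then $rh=s/2+\e$ and $h=O(\e^2)$, and we put $\kappa=1$.
Since $\p_s=(rh)^{-1}r\p_r$, each factor $(rh)^{-1}$ and each $s$-derivative of a
coefficient costs at most $C\kappa$. On the other hand,
\begin{equation}\label{negl}
\kappa^Mh^c\to0\quad\mbox{as}\ \e\to0,\quad\mbox{for all}\ M,c>0.
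\end{equation}
Insert (\ref{ident}), (\ref{div}) and $\sum\omega_j\p_jy_i=0$ into (\ref{Se}).
We see that $S_\e$ tends to the system
\begin{equation}\label{S0}
S_0:\qquad w_s+aw^\alpha w_q=bw^{1+\alpha},\qquad z_q=0.
\end{equation}
More precisely, for bounded $v$, each derivative of the coefficients of $S_\e-S_0$ is
$O(\kappa^Mh^{1/2})$ for some $M$.

\begin{prop}\label{prop:conv}
Let $\tau>\tau_*$, and suppose that $s_\e(T(\e))>\tau$ along a sequence $\e\to0$.
Along this sequence, $v\to(W,0)$ with all derivatives, uniformly on compact subsets of
${\cal G}\cap\{s<\tau\}$ lying over the chart $y$.
\end{prop}

\pf
Call a point {\it good} if this convergence holds in a neighbourhood of it, and {\it bad}
otherwise. Points with $p<-R$ are good, since $v=0$ there.

Next let $s$ lie in a compact subset of $(0,\tau_*)$, and let $q$ be bounded.
By (\ref{approx}), $h^{-1/\alpha}Du-W\wh\omega$ tends to zero together with all its
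derivatives by $\p_q$, $r\p_r$ and $\p_y$. The system for ${\bf u}$ then shows that
$L(\omega,0)\p_q(h^{-1/\alpha}Du)=O(r^{-1})$, again with these derivatives.
Multiplying by $E^T$ and integrating from $q=-R$, we get
\[
z=O(r^{-1}h^{-1/2})=O(\kappa h^{1/2}).
\]
By (\ref{negl}), $z\to0$ with all derivatives in $(s,q,y)$.
Each such derivative of $w$ is bounded by a power of $\kappa$. So the first equation of
$S_\e$ shows that $w_s+aw^\alpha w_q-bw^{1+\alpha}\to0$ with all derivatives.
We already know that the $(q,y)$-derivatives of $w$ converge to those of $W$.
Induction on the number of $s$-derivatives shows that all points with $s<\tau_*$ are good.

Suppose that $(s_2,p_2,y_2)\in{\cal G}$ is bad and $s_2<\tau$. Set
\[
\Phi=e^{M(s-s_2)}+e^{M(p-p_2)}+M|y-y_2|^2.
\]
The rectangle $[\tau_*/2,s_2]\times[-R-1,p_2]\times\{y_2\}$ lies in ${\cal G}$.
So, for large $M$, the set $\{\Phi\le3,\ s\ge\tau_*/2,\ p\ge-R-1\}$ is a compact subset of
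${\cal G}\cap\{s<\tau\}$. Let $X_3$ minimize $\Phi$ among the bad points of this set.
At $X_3$ we have $\Phi\le2$, $s\ge\tau_*$ and $p\ge-R$. Thus $X_3$ is an interior point,
and all nearby points with $\Phi<\Phi(X_3)$ are good.

In the coordinates $(s,p,y)$, the principal part of $S_0$ along $(W,0)$ is
$\diag(\p_s,\,Q_p^{-1}I\p_p)$. Its symbol at $d\Phi$ is positive definite.
Use $\Phi$ as the time variable near $X_3$. Choose a small truncated cone as in Lemma
\ref{lem:stab}, containing $X_3$ in its interior, whose base lies in $\{\Phi<\Phi(X_3)\}$.
Lemma \ref{lem:stab}, applied with every $k$, shows that $X_3$ is good.
This is a contradiction.
\qed

\section{Upper bound of the lifespan}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
Proposition \ref{prop:lower} gives $\liminf s_\e(T_\eta(\e))\ge\tau_*$ for every $\eta>0$.
For the upper bound, fix $\tau\in(\tau_*,2\tau_*)$, and suppose that
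\begin{equation}\label{contra}
s_\e(T(\e))>\tau\quad\mbox{along a sequence}\ \e\to0.
\end{equation}
Under the hypotheses of (i) we shall reach a contradiction. In the remaining case we shall
show that, for small $\e$ in this sequence, $|D^2u|$ exceeds a constant $\eta_0>0$
independent of $\tau$ at a point with $s_\e(t)<\tau$.
Letting $\tau\to\tau_*$ then proves the theorem.

Take $(p_1,\omega_1)$ from Lemma \ref{lem:point}, centre the chart $y$ at $\omega_1$, and put
$s_1=1/\zeta_1<\tau$. By (\ref{point}), the equation $s\zeta=1$ defines a smooth surface
$p=p_*(s,y)$ through $(s_1,p_1,0)$. Near this point,
\begin{equation}\label{side}
{\cal G}=\{p<p_*(s,y)\}.
\end{equation}
Indeed, $\zeta$ is increasing in $p$ near $p_1$, and for smaller $p$ we use the last
inequality of (\ref{point}) and compactness. The condition on $\xi$ follows from the last
assertion of Lemma \ref{lem:point} if $a\not\equiv0$, and from $\xi=\zeta$ if $a\equiv0$.
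By (\ref{contra}), $v$ is smooth in a fixed full neighbourhood of the corresponding point
$(s,q,y)$ for small $\e$.

\medskip\noindent
{\bf Case 1: $a\not\equiv0$.}
Since $s_1\xi<1$, the functions $W$ and $Q$ in (\ref{char}) are smooth in $(s,p,y)$ across
$p=p_*$. Let $W_*$ and $Q_*$ be their values on this surface, and introduce the coordinates
\[
\wt t=q-Q_*(s,y),\qquad\wt x=(s-s_1,y).
\]
By (\ref{Qp}) and (\ref{point}), $Q_p=0$ and $Q_{pp}<0$ on the surface.
Hence $Q-Q_*=-\rho^2/2$ for a smooth function $\rho$ with $\rho_p<0$.
We can use $(\rho,\wt x)$ in place of $(s,p,y)$, and then ${\cal G}=\{\rho>0\}$.
Let $c=\p_\rho W(0,0)$. At the origin,
\[
a\,\p_p(W^\alpha)=\frac{\xi-\zeta}{(1-s\xi)^2}<0.
\]
Therefore $\gamma=\alpha aW_*^{\alpha-1}c$, evaluated there, is positive.
In particular $c\ne0$. Substitute
\[
w=W_*(\wt x)+c\,\wt w,\qquad z=c\gamma^{1/2}\wt z,
\]
and divide the resulting symmetric system by $c^2\gamma$.
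Since $\p_sQ_*=aW_*^\alpha$, the system $S_0$ becomes
\begin{equation}\label{fold}
\frac a\gamma\left\{(W_*+c\wt w)^\alpha-W_*^\alpha\right\}\p_{\wt t}\wt w
+\frac1\gamma\p_{\wt x_1}\wt w=\wt B(\wt x,\wt w),\qquad\p_{\wt t}\wt z=0,
\end{equation}
with a smooth function $\wt B$. The coefficient of $\p_{\wt t}\wt w$ is $\wt w$ times a smooth
function equal to 1 at the origin. The solution $(W,0)$ becomes
\[
\wt w=\rho\,\vartheta(\rho,\wt x),\qquad\wt z=0,\qquad\rho=(-2\wt t)^{1/2},
\]
where $\vartheta$ is smooth and $\vartheta(0,0)=1$.
Inserting this into (\ref{fold}) and letting $(\rho,\wt x)\to0$, we find $\wt B(0,0)=-1$.
Thus (\ref{fold}) is normalized in the sense of (\ref{norm}).

Apply the dilation $Z_\mu$ of (M1). As $\mu\to0$, the system (\ref{fold}) tends to (M1) in
$C^k(K)$ by (\ref{contract}), and the above solution tends to $\bar v$ in
$C^k(\overline{\Sigma}_1)$. With $\delta$ from Proposition \ref{prop:M1}, fix $\mu$ so small
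that these two distances are below $\delta^2/2$ and $\delta/2$ in the norms of (\ref{adm}),
and that $\Omega$ corresponds to a compact subset of the neighbourhood where $v$ is smooth.

Now make the same substitutions, which do not depend on $\e$, in $(S_\e,v)$.
By (\ref{side}), $\overline{\Sigma}_1$ corresponds to a compact subset of ${\cal G}$.
The convergence $S_\e\to S_0$ and Proposition \ref{prop:conv} show that the resulting pair is
$\delta$-admissible for small $\e$. This contradicts Proposition \ref{prop:M1}.

\medskip\noindent
{\bf Case 2: $a\equiv0$.}
Now $q=p$ and $\zeta=\alpha bW_0^\alpha$. Put $\phi=1/\zeta$ and $\nu=-\phi_q(p_1,0)>0$.
Let $\beta$ be the real number with $\beta^\alpha b(\omega_1)=1$ and
$\beta W_0(p_1,\omega_1)>0$. Since $\zeta_1>1/(2\tau_*)$, both $|\beta|$ and $1/|\beta|$ are
bounded independently of $\tau$. Substitute
\[
\wt t=s-\phi(q,y),\qquad\wt x=(q-p_1,y),\qquad v=\beta\,(\wt w,\nu^{-1/2}\wt z),
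\]
and divide by $\beta^2$. Denote the transformed objects by $\wt S_\e$, $\wt S_0$ and $\wt v$.
The system $\wt S_0$ is
\[
\p_{\wt t}\wt w=\frac{b(\omega)}{b(\omega_1)}\wt w^{1+\alpha},\qquad
\frac1\nu\left(-\phi_q\p_{\wt t}+\p_{\wt x_1}\right)\wt z=0.
\]
The solution $(W,0)$ becomes $(b(\omega_1)/b(\omega))^{1/\alpha}\,\bar v(\wt t)$, where
$\bar v$ belongs to (M2).

Let $\lambda$ and $\delta$ be as in Proposition \ref{prop:M2}.
By (\ref{zoomS}), we can fix $j_0$, independent of $\e$, with the following properties.
First, $(\wt S_0)_{j,\psi}$ is within $\delta^2/2$ of (M2) for all $j\ge j_0$ and all $\psi$
satisfying (\ref{psi}).
Second, the dilation (\ref{zoom}) of the limit solution with $(j,\psi)=(j_0,0)$ is within
$\delta/2$ of $\bar v$ in $H^k(\Sigma_1)$.
Third, on the set in Proposition \ref{prop:M2}, $\wt v$ is smooth and
\begin{equation}\label{j0}
|\phi_q+\nu|\le\nu/4,\qquad\lambda^{j_0}\le\nu/4.
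\end{equation}
By (\ref{side}) and Proposition \ref{prop:conv}, Proposition \ref{prop:M2} applies to
$(\wt S_\e,\wt v)$ for small $\e$. It provides $J$ and $\psi$, depending on $\e$, such that
\begin{equation}\label{stop}
\|\wt v_{J,\psi}-\bar v\|_{H^k(\Sigma_1)}\le\delta,\qquad
\|(\wt S_\e)_{J,\psi}-(\wt S_0)_{J,\psi}\|_{C^k(K)}>\delta^2/2.
\end{equation}
The last norm is taken to be infinite if the coefficients are not defined on all of $K$.

Suppose first that $H=F^0(Du)$. Then the matrices in (\ref{Se}) do not depend on $v$, and
$B^\flat$ is a sum of homogeneous polynomials in $v$ of degrees $1$ and $1+\alpha$.
The matrices and the coefficients of these polynomials converge, with all derivatives, to
those of $S_0$. The operation (\ref{zoomS}) is bounded on systems of this form, uniformly in
$J$ and $\psi$. So the last norm in (\ref{stop}) tends to zero.
This contradiction completes the proof of (i).

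For general $H$, the terms just considered still tend to zero. It remains to estimate those
which come from $A^j({\bf u})-A^j(0)$ and from $F-F^0$. Put $N=\lambda^{-3J/\alpha}$, and define
\[
\mu=h^{1/\alpha}N,\qquad\Theta=\nu h^{-1}\mu^{1+\alpha}=\nu h^{1/\alpha}N^{1+\alpha}.
\]
We regard these as functions on $\Omega$, and let $\Theta^*$ be the maximum of $\Theta$.
We claim that
\begin{equation}\label{Theta}
\Theta^*>\eta_1\quad\mbox{for small}\ \e,
\end{equation}
where $\eta_1\in(0,1)$ does not depend on $\tau$.

Suppose instead that $\Theta^*\le\eta_1$ along a subsequence. Then $\mu=O(h^{1/3})$.
For $(X,w,z)\in K$, the coefficients of the original system are evaluated at
\[
{\bf u}=\beta\mu\left(w\,\wh\omega+(h/\nu)^{1/2}Ez\right)=O(\mu).
\]
In particular they are defined. By (\ref{Se}) and (\ref{zoomS}), the remaining terms
contribute $O(\kappa\mu^\alpha)$ through $A^s$ and $A^{y_i}$, and $O(\mu+\kappa\mu^\alpha)$
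through $B^\flat$. Each derivative costs at most $O(\kappa)$.
By (\ref{negl}), these contributions tend to zero in $C^k(K)$.

The matrix $A^q$ enters $(\wt S_\e)_{J,\psi}$ with the factors $-\phi_q-\p_1\psi$ and
$\lambda^J$, which are at most $2\nu$ by (\ref{j0}). So we must estimate
\begin{equation}\label{last}
\frac\nu h\,\wt P^T\left\{L(\omega,{\bf u})-L(\omega,0)\right\}\wt P,\qquad
\wt P=\left(\wh\omega,\ (h/\nu)^{1/2}E\right).
\end{equation}
The matrix in braces is $O(\mu^\alpha)$. Since $a\equiv0$, the part of degree $\alpha$ of
$\wh\omega\cdot L\wh\omega$ vanishes when $z=0$. Hence all entries of (\ref{last}), and their
derivatives in $(w,z)$ up to order $k$, are bounded by
\[
C\frac\nu h\mu^\alpha\left((h/\nu)^{1/2}+\mu\right)\le C(\Theta^{1/2}+\Theta),
\]
where $C$ is independent of $\tau$ once $\e$ is small.
Each derivative in the dilated variable $X$ costs a factor $C_\tau\lambda^{2J}\kappa$.
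After passing to a further subsequence, there are two possibilities.
If $\lambda^{2J}\kappa\to0$, the contribution of (\ref{last}) in $C^k(K)$ is at most
$C\eta_1^{1/2}+o(1)$.
If $\lambda^{2J}\kappa$ is bounded below, then $N=O(\kappa^{3/2})$, and the contribution tends
to zero by (\ref{negl}).
Choosing $\eta_1$ with $C\eta_1^{1/2}<\delta^2/4$, we contradict (\ref{stop}) in either case.
This proves (\ref{Theta}).

By (\ref{Theta}) and (\ref{negl}), $N/\kappa^M\to\infty$ for every $M$.
Thus $\lambda^{2J}\kappa\to0$, and so $\Theta/\Theta^*\to1$ uniformly on $\Omega$.
Let $w_J$ be the first component of $\wt v_{J,\psi}$. On $\Sigma_1$ we have $\bar w'\ge1/8$.
Hence (\ref{stop}) gives $\p_tw_J\ge1/10$ and $|\p_1w_J|\le1/100$ there.
At the corresponding points, (\ref{j0}) yields
\[
\p_q\wt w=N^{1+\alpha}\left\{(-\phi_q-\p_1\psi)\p_tw_J+\lambda^J\p_1w_J\right\}
\ge\frac{\nu N^{1+\alpha}}{40}.
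\]
The time derivative in (\ref{IVP}) is $\p_q$ at fixed $(s,y)$, and
$\wh\omega\cdot Du=2\beta h^{1/\alpha}\wt w$ by (\ref{v}). Therefore, for small $\e$,
\[
|D^2u|\ge\frac{|\beta|\Theta}{40}\ge\frac{|\beta|\eta_1}{80}
\]
at a point with $s_\e(t)<\tau$. The right hand side has a positive lower bound independent
of $\tau$. Taking $\eta_0$ below this bound proves (ii).
\qed

\begin{rem}\label{rem:last}
When $a\equiv0$, terms of higher order can prevent blow-up once the solution has left the
small regime. Take $n=2$ and $H=(\sin u_t)^{1+\alpha}$, for which $b\equiv1/2$.
All derivatives of $H$ are bounded, so $\|Du\|_{H^1}$ grows at most exponentially.
The inequality $\|\nabla u_t\|_{L^4}^2\le C\|\nabla u_t\|_{L^2}\|\nabla^2u_t\|_{L^2}$ then
bounds $\|Du\|_{H^2}$ on every finite time interval. Hence $T(\e)=\infty$, while
$T_\eta(\e)$ is finite for small $\eta$ and $\e$, and obeys Theorem \ref{thm:main} {\rm(ii)}.
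\end{rem}

\end{document}
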